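\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Gas flows with arbitrary vacuum]{Smooth gas flows with arbitrary vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There are two standard local theories for the isentropic Euler equations in the presence of vacuum. One requires the sound speed to be smooth across the vacuum boundary. The other requires a smooth boundary on which the gradient of the enthalpy never vanishes.

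We show that neither requirement is needed. In every dimension $n$ and for every adiabatic exponent $\gamma>1$, a solution exists for a positive time whenever the initial velocity is smooth and the initial enthalpy is the positive part of a smooth function, with bounded derivatives. The vacuum may be any closed set, and the order of vanishing may change from point to point. The particle flow extends to a smooth family of diffeomorphisms of $\R^n$. The solution is unique among bounded weak solutions satisfying the energy inequality, and its lifespan and bounds involve no nondegeneracy constant.

An example shows that a classical flow need not exist if the enthalpy is only assumed to lie in $H^s$ for every $s<n/2+2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An isentropic gas in $\R^n$ with adiabatic exponent $\gamma>1$ is governed by the Euler equations
\begin{equation}\label{euler}
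\rho_t+\dv(\rho u)=0,\qquad (\rho u)_t+\dv(\rho u\otimes u)+\nabla p=0,\qquad p=\frac{\kappa}{\gamma}\rho^{\gamma}.
\end{equation}
Throughout, $\kappa=\gamma-1$ and $\alpha=1/\kappa$. Where the density is positive, the \emph{enthalpy} $h=\rho^{\kappa}$ and the velocity $u$ satisfy
\begin{equation}\label{hu}
h_t+u\cdot\nabla h+\kappa h\dv u=0,\qquad u_t+u\cdot\nabla u+\nabla h=0.
\end{equation}
For $\gamma=2$ these are the shallow water equations, and $h$ is the depth. If $h$ is bounded below by a positive constant, the system is symmetrizable, and is locally well posed in $H^s$ for $s>n/2+1$; see Kato \cite{Kat}. The sound speed is $\sqrt{\kappa h}$, so this structure breaks down at vacuum.

Two ways around the difficulty are known. Makino, Ukai and Kawashima \cite{MUK} observed that \eqref{hu} is symmetric in the unknowns $(\sqrt h,u)$. This gives a local solution when $\sqrt{h_0}$ is sufficiently smooth on all of $\R^n$; see also Chemin \cite{Che}. At the other extreme is the \emph{physical vacuum} of Liu \cite{Liu} and Liu and Yang \cite{LY}, in which the gas fills a smooth domain and $\nabla h_0\neq0$ on its boundary. Local well-posedness in that case is due to Jang and Masmoudi \cite{JM1,JM3} and Coutand and Shkoller \cite{CS1,CS2}. A theory at low regularity, in all dimensions, was given by Ifrim and Tataru \cite{IT}. The survey \cite{JM2} discusses other rates of vanishing.

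Many simple data fall under neither theory. Examples are the enthalpies that agree near the origin with the positive part of
\begin{equation}\label{examples}
x_1^2+x_2^2,\qquad x_1x_2,\qquad x_1^3-x_2^2,\qquad x_1x_2^2,\qquad x_1^2-x_2^4 .
\end{equation}
In the plane these describe a dry point, two wedges meeting at a corner, a cusp, a boundary along which the physical vacuum condition degenerates, and two bodies in tangential contact. Even for smooth $h_0\ge0$, the square root cannot be repaired by writing $h_0=\sum a_j^2$ and evolving the $a_j$. Indeed, Bony, Broglia, Colombini and Pernazza \cite{BBCP} showed that for $n\geq4$ such a sum need not exist with $a_j\in C^2$. We know of no earlier existence theorem that covers all smooth enthalpies. Theorem \ref{main} below does so, and it also shows that smoothness persists at the degenerate points.

The proof decomposes the gas into balls of radius comparable to
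\[
r(x)=\bigl(|h_0(x)|+|\nabla h_0(x)|^2\bigr)^{1/2}.
\]
Decompositions of this kind were used by Fefferman and Phong \cite{FP} to write nonnegative functions as sums of squares. When such a ball is dilated to unit size the data become nondegenerate, \emph{while time is not rescaled at all}. So the physical vacuum theory applies on every ball for a common time. The local solutions fit together by the relative energy method of Dafermos \cite{Daf} and DiPerna \cite{DiP}, which has been used near vacuum in, for example, \cite{LXZ,GJW}.

The resulting bound for the $k$th derivatives of the flow is $r^{1-k}$, and this loss has to be removed. We do so by comparing the flow with polynomial approximate solutions, whose leading terms are the affine motions studied by Sideris \cite{Sid}. A linear precedent for smooth solvability under arbitrary degeneracy is Oleinik's theorem on weakly hyperbolic equations \cite{Ole}.

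We now recall the two results on which we rely. We write $B_a$ for the open ball of radius $a$ about the origin, and $C_b^\infty$ for the smooth functions which are bounded together with all their derivatives. A subset of $C_b^\infty$ is \emph{bounded} if the derivatives of each order are bounded uniformly over it.

\begin{definition}
A pair $(g,v)$ of smooth functions on a closed ball $B$, with values in $\R\times\R^n$, is \emph{nondegenerate} if $g<0$ on $\partial B$ and $\nabla g\neq0$ on $\{g=0\}$.
\end{definition}

\begin{theorem}[Ifrim and Tataru \cite{IT}]\label{physical}
Let $\mathcal K$ be a set of nondegenerate pairs that is compact in $C^\infty(B)$. There is $T_0>0$ such that for each $(g,v)\in\mathcal K$, the system \eqref{hu} has a solution for $0\le t\le T_0$ with initial values $(g,v)$ on $\{g>0\}$. Its domain moves with the velocity $u$, and $h=0$ on the boundary. The solution is smooth up to the boundary, and its derivatives of each order are bounded uniformly over $\mathcal K$.
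\end{theorem}

\begin{remark}
In \cite{IT} this appears as local well-posedness, including continuous dependence, in weighted Sobolev spaces $\mathbf H^{2k}$ for all large $k$, together with a continuation criterion whose control quantities do not depend on $k$. Compactness gives a common $T_0$ for one value of $k$, and the criterion shows that it serves for all $k$. Continuity in each $\mathbf H^{2k}$ and Sobolev embedding then give the uniform bounds.
\end{remark}

\begin{theorem}[Whitney \cite{Whi}]\label{whitney}
Let $f^{(\mu)}$, $\mu\in\mathbb Z_+^D$, be functions on a set $S\subset\R^D$. Suppose that for every $m$ there is $A_m$ such that, for $|\mu|\le m$ and $q,q'\in S$,
\[
|f^{(\mu)}(q)|\le A_m,\qquad
\Bigl|f^{(\mu)}(q')-\sum_{|\nu|\le m-|\mu|}f^{(\mu+\nu)}(q)\frac{(q'-q)^\nu}{\nu!}\Bigr|\le A_m|q'-q|^{m+1-|\mu|}.
\]
Then there is $f\in C_b^\infty(\R^D)$ with $\partial^\mu f=f^{(\mu)}$ on $S$, whose bounds depend only on $D$ and the sequence $(A_m)$.
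\end{theorem}

The uniformity of the bounds follows from the extension of finite order in \cite[Chapter VI]{Ste}. That gives $f_m\in C^{m,1}$, with derivatives of all orders controlled at a positive distance from $S$. One takes $f=f_0+\sum_m\theta_m(f_{m+1}-f_m)$. Here $\theta_m$ is a standard cutoff to a neighbourhood of $\overline S$ so thin that the $m$th term has $C^m$ norm at most $2^{-m}$.

The results of the paper depend on one another as follows.
\[
\begin{array}{ccc}
\fbox{Theorem \ref{relative}: relative energy} & & \\
\downarrow & & \\
\fbox{Theorem \ref{compare}: comparison of flows} & & \fbox{Theorem \ref{physical}: physical vacuum}\\
\downarrow & \swarrow & \\
\fbox{Lemma \ref{local}: the flow inside the gas} & & \fbox{Lemma \ref{taylor}: Taylor flows}\\
\downarrow & \swarrow & \\
\fbox{Lemma \ref{close}: approximation by Taylor flows} & & \\
\downarrow & & \\
\fbox{\fbox{Theorem \ref{main}: arbitrary vacuum}} & & \fbox{\fbox{Theorem \ref{rough}: rough enthalpies}}
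\end{array}
\]

\section{Statement of main existence theorems}

We use both the Eulerian and the Lagrangian descriptions of the gas. We write $s_\pm=\max\{\pm s,0\}$.

\begin{definition}
An \emph{admissible solution} with data $(\rho_0,u_0)$ is a pair of bounded measurable functions $\rho\ge0$ and $u$ which satisfies \eqref{euler} and
\[
E_t+\dv\bigl((E+p)u\bigr)\le0,\qquad E=\tfrac12\rho|u|^2+\tfrac1\gamma\rho^\gamma,
\]
in the sense of distributions. Test functions need not vanish at $t=0$, where $\rho$, $\rho u$ and $E$ are given the values determined by $(\rho_0,u_0)$.
\end{definition}

\begin{definition}
Let $g\in C^1$, and let $\zeta(t,z)$ be a $C^2$ map with $\zeta(0,z)=z$ and $J=\det D\zeta>0$, where $D$ is the spatial derivative. Put
\[
\cN_g\zeta=\zeta_{tt}+(D\zeta)^{-\mathrm{tr}}\,\nabla\bigl(gJ^{-\kappa}\bigr).
\]
We call $\zeta$ a \emph{flow} for $(g,v)$ if $\cN_g\zeta=0$ and $\zeta_t(0,\cdot)=v$ at all points where $g>0$.
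\end{definition}

Suppose that each $\zeta(t,\cdot)$ is injective, and define
\begin{equation}\label{fields}
h\circ\zeta=gJ^{-\kappa},\qquad u\circ\zeta=\zeta_t,\qquad \rho=h_+^\alpha .
\end{equation}
The first equation in \eqref{hu} then holds identically. The left side of the second, composed with $\zeta$, equals $\cN_g\zeta$.

If $\zeta$ is a flow, then $(\rho,u)$ is admissible wherever it is bounded, whatever the set $\{g>0\}$ may be. Indeed, $(\rho\circ\zeta)J=g_+^\alpha$ does not depend on $t$, so
\[
(\rho\psi)_t+\dv(\rho\psi u)=\rho(\psi_t+u\cdot\nabla\psi),\qquad \psi\in C^1 .
\]
Also $p=h_+^{1+\alpha}/(1+\alpha)$ is $C^1$, and $\nabla p=\rho\nabla h$. Taking $\psi=1$, $\psi=u_i$ and $\psi=\frac12|u|^2+h/\gamma$ gives \eqref{euler} and the energy equality.

The next two subsections give the stability estimates that we need. The third states the main theorem.

\subsection{The relative energy theorem}

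Put $P(s)=s_+^{1+\alpha}/(1+\alpha)$. Given $(\rho,u)$ and a reference pair $(H,U)$, in which $H$ may be negative, write $h=\rho^\kappa$ and $w=u-U$. Then $p=P(h)$ and $\rho=P'(h)$. Define
\[
\Phi=P(H)-P(h)-P'(h)(H-h)=\tfrac1\gamma\rho^\gamma-\rho H+P(H),\qquad \cE=\tfrac12\rho|w|^2+\Phi .
\]
By convexity $\Phi\ge0$, with equality exactly when $\rho=H_+^\alpha$.

\begin{theorem}\label{relative}
Let $(\rho,u)$ be an admissible solution on $[0,T)\times B_a$. Let $H$ and $U$ be Lipschitz, put $R=U_t+U\cdot\nabla U+\nabla H$, and suppose that almost everywhere
\[
H_t+U\cdot\nabla H+\kappa H\dv U=0,\qquad |R|^2\le K(\varepsilon^2+H_-).
\]
Then for almost every $t$,
\[
\int(a-\Lambda t-|y|)_+\,\cE(t,y)\,dy\le C\Bigl(\int_{B_a}\cE(0,y)\,dy+\varepsilon^2\Bigr).
\]
Here $\Lambda$ depends only on $\gamma$, $n$ and bounds for $\rho,|u|,|H|,|U|$. The constant $C$ depends in addition on bounds for $a$, $T$, $K$ and $|\nabla U|$.
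\end{theorem}

\begin{proof}
We begin with the two inequalities
\begin{equation}\label{phi}
\Phi\ge\rho H_-,\qquad \Phi\ge c\,\rho\,(H-h)^2 .
\end{equation}
The first is clear from the second formula for $\Phi$. For the other we may assume $h>0$. Then $|P'(s)-P'(h)|\ge c\,h^\alpha\min\{|s-h|/h,1\}$. Integrate this from $h$ to $H$, and use that $h$ and $H$ are bounded.

Put $\psi=\frac12|U|^2-H$, so that $\cE=E-\rho u\cdot U+\rho\psi+P(H)$. Since $U$, $\psi$ and $P(H)$ are Lipschitz,
\begin{align*}
(\rho u\cdot U)_t+\dv\bigl(\rho(u\cdot U)u+pU\bigr)&=\rho u\cdot(U_t+u\cdot\nabla U)+p\dv U,\\
(\rho\psi)_t+\dv(\rho\psi u)&=\rho(\psi_t+u\cdot\nabla\psi),\\
P(H)_t+\dv\bigl(P(H)U\bigr)&=-\kappa P(H)\dv U .
\end{align*}
Combine these with the energy inequality, and substitute
\[
U_t+u\cdot\nabla U=R-\nabla H+w\cdot\nabla U,\qquad H_t+u\cdot\nabla H=w\cdot\nabla H-\kappa H\dv U.
\]
The terms $\rho w\cdot\nabla H$ cancel, and we obtain
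\[
\cE_t+\dv\mathcal F\le-\rho w\cdot(w\cdot\nabla U)-\kappa\Phi\dv U-\rho w\cdot R,\qquad
\mathcal F=\cE u+\bigl(p-P(H)\bigr)w .
\]
By the first inequality in \eqref{phi}, the right side is at most $C(\cE+\varepsilon^2)$. Since $p-P(H)=\rho(h-H)-\Phi$, the second inequality gives $|\mathcal F|\le\Lambda\cE$. Now test against $(a-\Lambda t-|y|)_+$ and apply Gronwall's inequality.
\end{proof}

\subsection{The comparison theorem}

Here is the Lagrangian form of the last estimate. It makes no assumption on how $g$ vanishes.

\begin{theorem}\label{compare}
Given $0<\delta\le1$ and $M\geq1$, there are $\tau>0$ and $C$ with the following property. Let $T\le\tau$. Let $g\in C^2(\overline B_\delta)$ and $\zeta,\bar\zeta\in C^3([0,T]\times\overline B_\delta)$ have norms at most $M$. Suppose that $\zeta$ is a flow for $(g,v)$, that $\bar\zeta(0,z)=z$, and that
\[
|\cN_g\bar\zeta|\le\varepsilon\quad\text{and}\quad|\bar\zeta_t(0,\cdot)-v|\le\varepsilon\qquad\text{where }g>0 .
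\]
Then
\[
\int_{B_{\delta/4}}g_+^\alpha\,|\zeta-\bar\zeta|^2\,dz\le C\varepsilon^2,\qquad0\le t\le T.
\]
\end{theorem}

\begin{proof}
We may assume that $\{g>0\}$ is not empty. For small $\tau$, both maps are within $\delta/8$ of the identity, and their spatial derivatives are within $1/2$ of $I$. So they are diffeomorphisms onto sets containing $B_{3\delta/4}$, and they map $B_{\delta/4}$ into $B_{\delta/2}$.

Define $(\rho,u)$ from $\zeta$ by \eqref{fields}. Put $d(z)=\dist(z,\{g>0\})$, and define Lipschitz functions $H,U$ by
\begin{equation}\label{reference}
H\circ\bar\zeta=(g-d^2)(\det D\bar\zeta)^{-\kappa},\qquad U\circ\bar\zeta=\bar\zeta_t .
\end{equation}
The equation for $H$ in Theorem \ref{relative} holds, and $R\circ\bar\zeta=\cN_{g-d^2}\bar\zeta$. Since $\cN_g\bar\zeta$ is Lipschitz and $|\nabla d^2|\le2d$, we have $|R\circ\bar\zeta|\le\varepsilon+Cd$. Also $H_-\circ\bar\zeta\ge cd^2$, because $g\le0$ wherever $d>0$. Hence $|R|^2\le K(\varepsilon^2+H_-)$. At $t=0$ we have $H_+=g_+$, so $\Phi=0$ and $\cE\le C\varepsilon^2$.

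Apply Theorem \ref{relative} with $a=3\delta/4$, taking $\tau\le\delta/(8\Lambda)$. It gives $\int_{B_{\delta/2}}\rho|u-U|^2\le C\varepsilon^2$. After the change of variables $y=\zeta(t,z)$, this yields
\[
\int_{B_{\delta/4}}g_+^\alpha\,|\zeta_t-U(t,\zeta)|^2\,dz\le C\varepsilon^2 .
\]
Finally $|U(t,\zeta)-\bar\zeta_t|=|U(t,\zeta)-U(t,\bar\zeta)|\le C|\zeta-\bar\zeta|$, and Gronwall's inequality finishes the proof.
\end{proof}

\subsection{The existence theorem}

In the following statement $h_0$ may change sign, and the gas initially occupies $\Omega=\{h_0>0\}$.

\begin{theorem}\label{main}
Let $n\ge1$ and $\gamma>1$, and let $\fB$ be a bounded subset of $C_b^\infty(\R^n;\R\times\R^n)$. There is $T>0$ such that the following hold for every $(h_0,u_0)\in\fB$.
\begin{enumerate}
\item There is a flow $\eta$ for $(h_0,u_0)$ on $[0,T]\times\R^n$ such that $|D\eta-I|\le\frac12$, and $\eta-x$ lies in a bounded subset of $C_b^\infty$ depending only on $\fB$, $n$ and $\gamma$. In particular each $\eta(t,\cdot)$ is a diffeomorphism of $\R^n$. The functions $h,u$ given by \eqref{fields} are in $C_b^\infty([0,T]\times\R^n)$, and they solve \eqref{hu} on the closure of $\{h>0\}$.
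\item The pair $(h_+^\alpha,u)$ is an admissible solution with data $((h_0)_+^\alpha,u_0)$. Every admissible solution on $[0,T)\times\R^n$ with these data has the same density and momentum.
\item If $(h_0^j,u_0^j)\in\fB$ converge locally uniformly to $(h_0,u_0)$, then $h^j_+\to h_+$ locally uniformly. Moreover $(h^j,u^j)\to(h,u)$ with all derivatives, locally uniformly on the closure of $\{h>0\}$.
\end{enumerate}
\end{theorem}

\begin{corollary}
In the setting of Theorem \ref{main}:
\begin{enumerate}
\item The gas at time $t$ occupies $\eta(t,\Omega)$, and $h(t,\eta(t,x))$ is $h_0(x)$ times a smooth positive function. Thus every singularity of the boundary persists up to diffeomorphism, and each boundary point keeps its order of vanishing.
\item A boundary point at which $\nabla h_0=0$ moves with constant velocity.
\item If $h_0\ge0$, the vacuum free solutions with data $(h_0+\varepsilon,u_0)$, $0<\varepsilon\le1$, exist on a common time interval, with bounds for all derivatives of $h$ and $u$ that are independent of $\varepsilon$. They converge as $\varepsilon\to0$, in the sense of part (3) of the theorem.
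\end{enumerate}
\end{corollary}

\begin{proof}
The first part is \eqref{fields}. At a point as in the second part, $\cN_{h_0}\eta=0$ holds by continuity and reduces to $\eta_{tt}=0$. For the third, add the data $(h_0+\varepsilon,u_0)$ to $\fB$.
\end{proof}

\begin{remark}
Every closed subset of $\R^n$ is the zero set of a nonnegative function in $C_b^\infty$, so it can occur as the vacuum. All the examples in \eqref{examples} are covered. For physical vacuum data, the new information is that neither $T$ nor the bounds deteriorate as $\inf_{\partial\Omega}|\nabla h_0|\to0$.
\end{remark}

\begin{remark}
It is the enthalpy, and not the density or the sound speed, that has to be smooth. Indeed, any flow satisfies $\nabla h_0=-\eta_{tt}(0,\cdot)$ on $\Omega$. We do not determine the least finite smoothness that suffices. Theorem \ref{rough} gives a lower bound for it.
\end{remark}

\section{Scale decompositions}

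Fix $\fB$ and $(h_0,u_0)\in\fB$. Constants in this section depend on $\fB$, $n$ and $\gamma$. Unless we say otherwise, they may also depend on the orders of the derivatives being estimated and on the integer $N$ introduced below. They never depend on the particular data or on the points considered. We write $\partial^\beta$ for spatial derivatives.

The function $r=(|h_0|+|\nabla h_0|^2)^{1/2}$ is bounded, and is positive on $\Omega$. Taylor's formula gives $C_0\ge1$ such that
\begin{equation}\label{slow}
r(y)\le C_0\bigl(r(x)+|x-y|\bigr).
\end{equation}
Applying this in both directions shows that $r(y)\approx r(x)$ when $|x-y|\le r(x)/(2C_0)$.

\begin{definition}
The \emph{rescaling} of $h_0$, $u_0$ and a map $\eta$, about the point $x$ at scale $\lambda>0$, is
\[
g(z)=\frac{h_0(x+\lambda z)}{\lambda^2},\qquad
v(z)=\frac{u_0(x+\lambda z)-u_0(x)}{\lambda},\qquad
\zeta(t,z)=\frac{\eta(t,x+\lambda z)-x-tu_0(x)}{\lambda}.
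\]
\end{definition}

Note that $t$ is unchanged, and that
\begin{equation}\label{scaling}
(\cN_g\zeta)(t,z)=\lambda^{-1}(\cN_{h_0}\eta)(t,x+\lambda z).
\end{equation}
If $r(x)\le\lambda\le C$, then $g$ and $v$ lie in a fixed bounded subset of $C^\infty(\overline B_3)$. If $x\in\Omega$ and $\lambda=r(x)$, then in addition
\begin{equation}\label{normal}
g(0)>0,\qquad g(0)+|\nabla g(0)|^2=1 .
\end{equation}

We also need approximate solutions that are polynomials in space.

\begin{definition}
Let $N\ge2$. The \emph{Taylor flow} of degree $N$ at $x$ is the polynomial $Q_x(t,y)$ in $y$, of degree at most $N$, determined by the following conditions. First, $Q_x(0,y)=y$. Second, $\partial_tQ_x(0,\cdot)$ is the Taylor polynomial of $u_0$ of degree $N$ at $x$. Third, for each $t$ the Taylor polynomial of $\cN_{h_0}Q_x$ of degree $N$ at $x$ vanishes.
\end{definition}

The three lemmas below construct the flow inside the gas, construct the Taylor flows, and show that the two are close where $r$ is small. It is essential that the time interval does not depend on $N$.

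\subsection{The three lemmas}

\begin{lemma}\label{local}
There are $\delta,T>0$ and a smooth flow $\eta$ for $(h_0,u_0)$ on $[0,T]\times\Omega$ with the following property. For each $x\in\Omega$, the rescaling of $\eta$ about $x$ at scale $r(x)$ agrees, on $B_\delta\cap\{g>0\}$, with a flow $\zeta_x$ for $(g,v)$ that lies in a fixed bounded subset of $C^\infty([0,T]\times\overline B_\delta)$. In particular,
\begin{equation}\label{lossy}
\bigl|\partial_t^l\partial^\beta\bigl(\eta-x-tu_0\bigr)(t,x)\bigr|\le C\,r(x)^{1-|\beta|},\qquad x\in\Omega.
\end{equation}
\end{lemma}

\begin{proof}
Rescale about $x\in\Omega$ at scale $r(x)$, and put
\[
q(z)=g(0)+\nabla g(0)\cdot z-|z|^2=a^2-|z-z_0|^2 .
\]
Here $z_0=\frac12\nabla g(0)$, and \eqref{normal} gives $|z_0|\le\frac12$ and $\frac12\le a\le1$. Let $\chi$ be a fixed smooth function, equal to $1$ on $B_2$ and supported in $B_3$, and set
\[
\tilde g(z)=q(z)+\chi(z/\delta)\bigl(g(z)-q(z)\bigr).
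\]
Then $\tilde g=g$ on $B_{2\delta}$. Since $g-q$ vanishes to second order at $0$, we have $\|\tilde g-q\|_{C^1}\le C\delta$. Fix $\delta\le1/(2C_0)$ small. Then $\{\tilde g>0\}$ is a $C^1$ small perturbation of the ball $\{q>0\}$. Moreover $|\nabla\tilde g|\ge\frac12$ on $\{\tilde g=0\}$, and $\tilde g\le-1$ on $\partial B_3$. So the closure in $C^\infty(\overline B_3)$ of the set of all such pairs $(\tilde g,v)$ is a compact set of nondegenerate pairs.

Theorem \ref{physical} provides solutions on a common interval $[0,T_0]$. Their particle trajectories are flows for $(\tilde g,v)$ on $\{\tilde g>0\}$, with uniform bounds on all derivatives. These domains have uniform Lipschitz character. We may therefore extend the displacements to $\R^n$ by Stein's linear extension operator \cite[Chapter VI]{Ste}, keeping the bounds. For $t$ in a fixed smaller interval the Jacobians remain positive. This gives a flow $\zeta_x$ for $(g,v)$ on $\overline B_{2\delta}$. Undoing the rescaling gives a flow $\eta_x$ for $(h_0,u_0)$ on the ball of radius $2\delta r(x)$ about $x$.

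Now let $x'\in\Omega$ with $|x'-x|<\delta r(x)$, and put $\delta'=\delta/(2C_0)$. By \eqref{slow}, $r(x')\approx r(x)$, and both $\eta_x$ and $\eta_{x'}$ are defined on the ball of radius $\delta'r(x')$ about $x'$. Their rescalings about $x'$ at scale $r(x')$ are flows for the same data, and are uniformly bounded in $C^3$. Theorem \ref{compare} with $\varepsilon=0$ shows that $\eta_x(t,x')=\eta_{x'}(t,x')$ for $t\le T$, where $T>0$ is uniform.

Hence $\eta(t,x)=\eta_x(t,x)$ defines a map on $[0,T]\times\Omega$ which agrees with $\eta_x$ at the points of $\Omega$ within $\delta r(x)$ of $x$. It has the stated properties.
\end{proof}

\begin{lemma}\label{taylor}
There are $T_1>0$ and $M_1$, both independent of $N$, and numbers $0<r_N\le1$, such that $Q_x$ exists on $[0,T_1]$ whenever $r(x)\le r_N$, and has the following properties.
\begin{enumerate}
\item For $|y-x|\le r_N$, all derivatives of $Q_x(t,y)-y$ are bounded, $|DQ_x-I|\le\frac12$, and
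\[
|\partial_t^l\partial^\beta\cN_{h_0}Q_x(t,y)|\le C|y-x|^{N+1-|\beta|},\qquad|\beta|\le N.
\]
\item If $r(x)>0$, the rescaling of $Q_x$ about $x$ at scale $r(x)$ has norm at most $M_1$ in $C^3([0,T_1]\times\overline B_1)$. Its higher derivatives are bounded as well.
\item If $r(x)$, $r(y)$ and $|x-y|$ are at most $\lambda$, where $0<\lambda\le r_N$, then
\[
|\partial_t^l\partial^\beta(Q_x-Q_y)(t,y)|\le C\lambda^{N+1-|\beta|},\qquad|\beta|\le N.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The definition of $Q_x$ is a system of second order ordinary differential equations for its Taylor coefficients at $x$. The right side does not involve the constant coefficient. It is smooth in the others as long as $F(t)=DQ_x(t,x)$ has positive determinant. It also depends smoothly on the Taylor coefficients of $h_0$ at $x$ up to order $N+1$. These parameters, and the initial values of the coefficients of positive degree, lie in a fixed compact box.

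Consider first the parameter values for which $h_0(x)=0$ and $\nabla h_0(x)=0$. The part of the system of degree one is then
\begin{equation}\label{affine}
F''=-(\det F)^{-\kappa}F^{-\mathrm{tr}}\,\nabla^2h_0(x),\qquad F(0)=I,\quad F'(0)=Du_0(x).
\end{equation}
Choose $T_1$ so that $|F-I|\le\frac14$ on $[0,T_1]$. Neither $T_1$ nor the $C^3$ norm of this solution involves $N$.

For $j\ge2$, the coefficients of degree $j$ enter $DQ_x$ in degree $j-1$. Since $h_0$ vanishes to second order at $x$, they enter $\cN_{h_0}Q_x$ only in degrees at least $j$, and in degree $j$ they enter linearly. Thus the system is triangular, and after \eqref{affine} each equation is linear in its own unknown. So the solution exists on all of $[0,T_1]$.

By smooth dependence on parameters and compactness, there is $r_N$ such that the solution still exists on $[0,T_1]$, with bounded coefficients, when $r(x)\le r_N$. We may also require that $F$ be within $\frac18$ of the solution of \eqref{affine} in $C^3([0,T_1])$. Time derivatives of higher order are bounded by differentiating the system. After decreasing $r_N$, part (1) follows from Taylor's formula.

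For (2), let $c(t)=Q_x(t,x)$. The part of the system of degree zero is
\[
c''=-(\det F)^{-\kappa}F^{-\mathrm{tr}}\nabla h_0(x)-h_0(x)\,F^{-\mathrm{tr}}\,\nabla\bigl[(\det DQ_x)^{-\kappa}\bigr](t,x).
\]
Here $|\nabla h_0(x)|\le r(x)$ and $|h_0(x)|\le r(x)^2$. So in $C^3$, the rescaled constant coefficient $(c-x-tu_0(x))/r(x)$ is bounded by a constant independent of $N$, plus $O(r(x))$. The rescaled linear coefficient is $F$. The rescaled coefficients of degree $j\geq2$ are $O(r(x)^{j-1})$. Decreasing $r_N$ once more gives (2).

For (3), rescale $Q_y$ and $Q_x$ about $y$ at scale $\lambda$, and let $a(t)$ and $b(t)$ be the resulting vectors of Taylor coefficients at the origin. Their components of positive degree are bounded, and their linear parts lie in the convex set $|F-I|\le\frac12$. By \eqref{scaling} and part (1),
\[
a''=G(a),\qquad b''=G(b)+e(t),
\]
where $e$ and its derivatives are $O(\lambda^N)$. The function $G$ does not depend on the constant coefficient. It has uniformly bounded derivatives on the relevant set, because $r(y)\le\lambda$ makes the rescaled enthalpy bounded. Also $a(0)=b(0)$, and $a'(0)-b'(0)=O(\lambda^N)$ by Taylor's formula for $u_0$.

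Gronwall's inequality gives $|a-b|+|a'-b'|\le C\lambda^N$. Differentiating the equations gives the same bound for all time derivatives. Undoing the rescaling proves (3).
\end{proof}

\begin{lemma}\label{close}
After $T$ has been decreased once, independently of $N$, we have for all $N\ge2$ and all $l,\beta$,
\[
|\partial_t^l\partial^\beta(\eta-Q_x)(t,x)|\le C\,r(x)^{N/2+1-|\beta|},\qquad 0\le t\le T,\quad x\in\Omega,\quad r(x)\le r_N .
\]
\end{lemma}

\begin{proof}
Write $r=r(x)$. Let $\bar\zeta$ be the rescaling of $Q_x$ about $x$ at scale $r$, and put $f=\zeta_x-\bar\zeta$. By \eqref{scaling} and Lemma \ref{taylor}(1), both $\cN_g\bar\zeta$ and $\bar\zeta_t(0,\cdot)-v$ are $O(r^N)$ on $B_\delta$. By Lemma \ref{taylor}(2), the constant $M$ in Theorem \ref{compare} can be chosen independently of $N$, and hence so can $\tau$. For $T\le\min\{T_1,\tau\}$ we obtain
\begin{equation}\label{small}
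\int_{B_{\delta/4}}g_+^\alpha|f|^2\,dz\le Cr^{2N},\qquad0\le t\le T.
\end{equation}
All derivatives of $f$ are bounded, and we now interpolate.

There is a uniform $0<s_0\le\min\{T,\delta/4\}$ such that for $s\le s_0$, the ball $B_s$ contains a ball $B'$ of radius $s/8$ on which $g\ge s/8$. This is clear if $g(0)\ge\frac12$. Otherwise $|\nabla g(0)|^2\geq\frac12$ by \eqref{normal}, and we centre $B'$ at $\frac s2\nabla g(0)/|\nabla g(0)|$.

Let $I\subset[0,T]$ be an interval of length $s$ containing $t$. On $I\times B'$, the function $f$ differs from its Taylor polynomial of degree $k\ge l+|\beta|$ at $(t,0)$ by $O(s^{k+1})$. Equivalence of norms on polynomials of degree $k$, together with \eqref{small}, gives
\[
s^{l+|\beta|}\,|\partial_t^l\partial^\beta f(t,0)|\le Cr^Ns^{-(\alpha+n)/2}+Cs^{k+1}.
\]
Take $s=s_0r^\sigma$, where $\sigma>0$ is so small that $\sigma\bigl(l+|\beta|+(\alpha+n)/2\bigr)\le N/2$. Then take $k$ so large that $\sigma(k+1-l-|\beta|)\ge N/2$. We get $|\partial_t^l\partial^\beta f(t,0)|\le Cr^{N/2}$, which is the assertion in rescaled form.
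\end{proof}

\subsection{Proof of the main existence theorem}

We now combine the three lemmas with Whitney's theorem.

\begin{proof}[Proof of Theorem \ref{main}]
Put $\xi(t,x)=\eta(t,x)-x-tu_0(x)$ on $[0,T]\times\Omega$. We first note that \emph{all derivatives of $\xi$ are bounded}. Given $l$ and $\beta$, take $N=2|\beta|+2$. Where $r(x)>r_N$ we use \eqref{lossy}. Where $r(x)\le r_N$ we use Lemma \ref{close} and Lemma \ref{taylor}(1).

Next, let $\Pi_x$ denote the spatial Taylor polynomial of degree $m$ at $x$. We claim that
\begin{equation}\label{remainder}
|\partial_t^l\partial^\beta(\eta-\Pi_x\eta)(t,y)|\le C|x-y|^{m+1-|\beta|},\qquad x,y\in\Omega,\quad|\beta|\le m .
\end{equation}
This is equivalent to the same estimate for $\xi$. Let $\delta_1>0$ be a small uniform constant.

\textbf{Case} $|x-y|\le\delta_1r(x)$. Rescale about $x$ at scale $r(x)$, so that $y$ becomes a point $z$ with $|z|\le\delta_1$ and $g(z)>0$. If $g(0)\ge\frac12$, the segment from $0$ to $z$ lies in $\{g>0\}$.

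Otherwise put $e=\nabla g(0)/|\nabla g(0)|$, so that $\partial_eg\ge\frac12$ on $B_{3\delta_1}$. Consider the polygonal path through $0$, $|z|e$, $z+|z|e$ and $z$. On its first and last segments $g>0$ by monotonicity. On the middle segment $g\ge\frac12|z|-C|z|^2>0$.

Thus $x$ and $y$ are joined within $\Omega$ by at most three segments of length $|x-y|$. Since all derivatives of $\xi$ are bounded on $\Omega$, Taylor's formula along these segments gives \eqref{remainder}.

\textbf{Case} $|x-y|>\delta_1r(x)$. By \eqref{slow} there is $C_1$ such that $\lambda=C_1|x-y|$ bounds $r(x)$, $r(y)$ and $|x-y|$. Take $N=2m+2$. If $\lambda>r_N$, then \eqref{remainder} follows from the boundedness of the derivatives of $\xi$. If $\lambda\le r_N$, write
\[
\eta-\Pi_x\eta=(\eta-Q_y)+(Q_y-Q_x)+(Q_x-\Pi_xQ_x)+\Pi_x(Q_x-\eta).
\]
Apply $\partial_t^l\partial^\beta$ and evaluate at $(t,y)$. Each of the four terms is $O(\lambda^{m+1-|\beta|})$. For the first this is Lemma \ref{close} at $y$, and for the second it is Lemma \ref{taylor}(3). For the third it is Taylor's formula with Lemma \ref{taylor}(1). For the fourth it is Lemma \ref{close} at $x$, applied to each coefficient. This proves \eqref{remainder}.

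Now expand first in $t$ at a fixed point of $\Omega$, and then in space by \eqref{remainder}. This shows that the derivatives of $\xi$ satisfy the hypotheses of Theorem \ref{whitney} on $[0,T]\times\Omega$, with uniform constants. So $\xi$ has an extension lying in a fixed bounded subset of $C_b^\infty$. Subtract from it the function $\xi(0,x)+t\xi_t(0,x)$, which vanishes for $x\in\Omega$, and put $\eta=x+tu_0+\xi$ on $[0,T]\times\R^n$. Then $\eta(0,x)=x$ and $|D\eta-I|\le Ct$. After a last reduction of $T$ we have $|D\eta-I|\le\frac12$. This proves part (1).

We saw in Section 2 that a flow gives an admissible solution. For uniqueness, put $d(x)=\min\{1,\dist(x,\Omega)\}$, and define $H,U$ by \eqref{reference} with $\bar\zeta=\eta$ and $g=h_0$. These functions are bounded and Lipschitz, with $H_+=h_+$ and $U=u$. The function $\cN_{h_0}\eta$ is bounded and Lipschitz, and vanishes on $\Omega$. So, as in the proof of Theorem \ref{compare}, we have $|R|^2\le KH_-$.

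Given any admissible solution with the same data, apply Theorem \ref{relative} with $\varepsilon=0$ on arbitrarily large balls. Since $\cE$ vanishes initially, it vanishes almost everywhere. Hence the density of that solution is $h_+^\alpha$, and its momentum is $h_+^\alpha u$. This proves part (2).

For part (3), the uniform bounds show that every subsequence of the flows $\eta^j$ has a further subsequence that converges locally uniformly with all derivatives. The limit is a flow for $(h_0,u_0)$ consisting of diffeomorphisms, because $h_0^j(x)>0$ for large $j$ at each $x\in\Omega$. By part (2), its fields $h^*,u^*$ satisfy $h^*_+=h_+$, and $u^*=u$ on $\{h>0\}$. By continuity, all their derivatives agree with those of $h,u$ on the closure of this set. As the limit there does not depend on the subsequence, part (3) follows.
\end{proof}

\section{A counterexample for rough enthalpies}

Without vacuum, data in $H^s$ with $s>n/2+1$ give a classical solution. The scaling used in Section 3 preserves the size of $\nabla^2h_0$, which suggests that an arbitrary vacuum costs a further derivative. The next theorem confirms that at least this much is lost. It applies the virial argument for compactly supported solutions, as in \cite{MUK}, to a sequence of shrinking bumps.

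\begin{theorem}\label{rough}
Let $n\ge1$ and $\gamma>1$. There is a compactly supported function $h_0\ge0$, smooth away from the origin, which lies in $C^{1,\theta}$ for every $\theta<1$ and in $H^s$ for every $s<n/2+2$, and has the following property. For no $T>0$ is there a $C^2$ flow $\eta$ for $(h_0,0)$ on $[0,T]\times\R^n$ with each $\eta(t,\cdot)$ injective.
\end{theorem}

\begin{proof}
Let $b\in C_c^\infty(\R^n)$ be positive in $B_1$ and zero elsewhere. For $j\ge2$ put $x_j=2^{-j}e_1$ and $\lambda_j=4^{-j}$, and let $D_j$ be the ball of radius $\lambda_j$ about $x_j$. These balls have disjoint closures. Set
\[
h_0(x)=\sum_{j\ge2}j\lambda_j^2\,b\Bigl(\frac{x-x_j}{\lambda_j}\Bigr).
\]
The $j$th term has $C^{1,\theta}$ norm $O(j\lambda_j^{1-\theta})$, and $H^s$ norm $O(j\lambda_j^{2+n/2-s})$ for $s\ge0$. So $h_0$ has the stated regularity.

Suppose that $\eta$ exists. On $\partial D_j$ we have $h_0=0$ and $\nabla h_0=0$, so $\eta_{tt}=0$ there by continuity. Since the initial velocity is zero, $\eta(t,\cdot)$ fixes $\partial D_j$ pointwise. Being a diffeomorphism onto its image, it therefore maps $D_j$ onto itself. Put
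\[
m_j=\int_{D_j}h_0^\alpha\,dx,\qquad I(t)=\int_{D_j}h_0^\alpha\,|\eta(t,x)-x_j|^2\,dx .
\]
Then $0\le I\le m_j\lambda_j^2$ and $I'(0)=0$. The pressure is $C^1$ and vanishes on $\partial D_j$. Integration by parts and Jensen's inequality thus give
\[
I''=2\int_{D_j}\rho|u|^2\,dy+2n\int_{D_j}p\,dy\ge c\,m_j\Bigl(\frac{m_j}{|D_j|}\Bigr)^{\kappa}=c'\,j\,m_j\lambda_j^2,
\]
with $c'>0$ independent of $j$. Hence $c'jT^2\le2$ for every $j$, which is impossible.
\end{proof}

\end{document}
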